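\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\Err}{\mathcal R}
\newcommand{\G}{\mathcal G}
\newcommand{\Hd}{\mathsf H}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{On the convergence rate of Cheeger cuts of random geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a logarithmic factor, the rate at which the Cheeger constant of a random geometric graph converges to that of the underlying closed manifold. For $n$ points and connection radius $\e$ in dimension $d$, the rate is $\e^2+(n\e^d)^{-1}$ if $d\ge3$ and $\e^2+(n\e^2)^{-2/3}$ if $d=2$. For $d\le7$ the upper bound holds on every manifold; for $d\ge8$ we assume that the continuum minimizers are smooth. The proof treats the sampling noise as a field of \emph{ghost forces}. It uses (i) a discrete Gauss--Green formula for the cut, and (ii) a globally continuous function representing the cut, on which part of the work of these forces can be computed.
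\end{abstract}
\maketitle

\section{Introduction}

Many clustering methods join nearby data points by edges and look for a balanced partition that cuts few of them. The Cheeger cut is the basic example. When the data are sampled from a manifold, it is a discretization of an isoperimetric problem on a random mesh. For a \emph{fixed} smooth set, the number of cut edges is a well understood estimator of the perimeter \cite{GSB}. A minimizer, however, is selected among $2^n$ subsets after the sample has been seen, and it takes advantage of the noise. The difficulty is to find out how much it gains.

Consistency was proved for a restricted class of cuts in \cite{APP}. For true minimizers it was proved in \cite{GSBLB}, using the $\Gamma$-convergence result of \cite{GS}, and down to the connectivity scale in \cite{MP}. The best rates known to us are due to Garc\'ia Trillos, Murray and Thorpe \cite{GMT}. With $n$ points in dimension $d$ and an optimized radius $\e$, their bound for the error in the Cheeger constant is essentially $n^{-1/(4d+2)}$. To our knowledge the true order of the error has remained open.

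Here we prove that the discrete and continuum Cheeger constants satisfy, with high probability,
\begin{equation}\label{main}
|h_n-h|\le C\big(\e^2+(\log n)^4(n\e^d)^{-\alpha}\big),\qquad
\alpha=\begin{cases}2/3,&d=2,\\ 1,&d\ge3.\end{cases}
\end{equation}
The exponent $\alpha$ cannot be improved on any manifold to which the result applies. On the round sphere the whole bound is attained, apart from the logarithm. The best choice of $\e$ therefore gives, up to logarithms, the rate
\[
n^{-2/5}\quad(d=2),\qquad n^{-2/(d+2)}\quad(d\ge3).
\]
The continuum minimizers need not be unique or nondegenerate. We use only that they are smooth. This is a theorem for $d\le7$ and an assumption for $d\ge8$.

We borrow an analogy and one device from atomistic-to-continuum coupling. There, spurious forces in a homogeneous state are called ghost forces. Makridakis, Mitsoudis and Rosakis \cite{MMR}, following Shapeev \cite{Sha}, compute their work by writing long range differences as integrals of gradients of underlying globally continuous functions. On a lattice their bond volumes tile space, and the work vanishes by the Gauss--Green theorem. On a random sample a flat interface is subject to ghost forces which are large at every point. We use a similar representation to measure their work at the coarsest scale. The bonds now fill the control volumes evenly only in the mean, so this part of the work becomes a sum of mesh differences multiplied by centered, locally dependent random variables. These can be estimated for all cuts at once.

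Several other ingredients have precedents. Calibrations of nonlocal perimeters by foliations are due to Cabr\'e \cite{Cab} and Pagliari \cite{Pag}. A Lyapunov--Schmidt reduction for degenerate isoperimetric sets appears in \cite{CES}. Summation over dyadic scales is familiar from matching problems \cite{AKT}. The exponent $2/3$ is the one suggested by Larkin's heuristic for weakly pinned lines \cite{Lar}.

The rest of Section 1 fixes notation. Section 2 introduces an intermediate nonlocal model and localizes the discrete minimizers. In Section 3 we relate the long range differences of a cut to a function defined on thin control volumes. Section 4 contains the key estimate for the ghost forces. The main result, Proposition \ref{rate}, is proved in Section 5, and its optimality in Section 6.

\subsection{Notation}
\emph{Sample and graph.} Let $M$ be a smooth, closed, connected Riemannian manifold of dimension $d\ge2$ and volume one. Let $X_1,\dots,X_n$ be independent uniform points of $M$. Two of them form a \emph{bond} if their distance is less than $\e$. We put
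\[
\rho=n\e^d,\qquad \sigma=\int_{|z|<1}(z_1)_+\,dz=\frac{\omega_{d-1}}{d+1},
\]
where $\omega_{d-1}$ is the volume of the unit ball of $\mathbb R^{d-1}$.

\smallskip\noindent
\emph{Discrete and continuum problems.} For a subset $A$ of the sample, or of $M$, let $\mu_n(A)$ be the fraction of sample points in $A$, and let
\[
E_n(A)=\frac{\#\{\text{bonds with exactly one endpoint in }A\}}{\sigma n^2\e^{d+1}} .
\]
With $b(x)=\min(x,1-x)$, the Cheeger constants are
\[
h_n=\min_{0<\mu_n(A)<1}\frac{E_n(A)}{b(\mu_n(A))},\qquad
h=\min_{0<|F|<1}\frac{\Per(F)}{b(|F|)} .
\]
Minimizers of the second problem are called \emph{Cheeger sets}. By the isoperimetric inequality and compactness in $BV$, they form a nonempty compact subset of $L^1(M)$. We assume throughout:
\begin{equation}\label{smooth}
\text{every Cheeger set has smooth boundary.}
\end{equation}
A Cheeger set minimizes perimeter for its volume. Hence its boundary has constant mean curvature, and \eqref{smooth} always holds if $d\le7$; see \cite{Mor}.

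\smallskip\noindent
\emph{Parameters and constants.} We assume that $n$ is large and that
\begin{equation}\label{range}
\rho\ge(\log n)^{10},\qquad \e\le(\log n)^{-2}.
\end{equation}
With $\alpha$ as in \eqref{main}, set
\[
\Err=\e^2+(\log n)^4\rho^{-\alpha},\qquad \lambda_0=\Err^{1/2}.
\]
Then $\Err\to0$. Since $n^{-1/2}=\rho^{-1/2}\e^{d/2}$, Young's inequality gives
\begin{equation}\label{young}
\frac{\log n}{\sqrt n}\le(\log n)\rho^{-1/2}\e^{(d-1)/2}\lesssim\Err,\qquad n^{-1/2}=o(\e^2+\rho^{-\alpha}).
\end{equation}
The constants $c$, $C$, and those implied by $\lesssim$ and $\asymp$, are independent of $n$ and $\e$. An estimate holds \emph{with high probability} (w.h.p.) if, for each $K$, it holds with probability at least $1-n^{-K}$ for large $n$, with constants depending on $K$. Polynomially many estimates of this kind hold simultaneously w.h.p.

\section{The nonlocal perimeter and sums over bonds}

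The expected cut provides a model lying between the discrete and the continuum one. Let $F$ be given near its boundary by $\{t<0\}$, where $t$ is smooth and $\nabla t\ne0$. Writing $t'=t(x')$, define
\begin{align*}
\Per_\e(F)&=\frac1{\sigma\e^{d+1}}\iint_{\dist(x,x')<\e}\one_F(x)(1-\one_F(x'))\,dx\,dx',\\
H_\e(x)&=\frac1{\sigma\e^{d+1}}\int_{\dist(x,x')<\e}\sgn(t'-t)\,dx'.
\end{align*}

\begin{lemma}\label{bias}
Let $H(x)$ be the sum of the principal curvatures at $x$ of the level set of $t$ through $x$. Then
\[
\Per_\e(F)=\Per(F)+O(\e^2),\qquad H_\e=H+O(\e).
\]
The constants are uniform as long as, on a fixed neighbourhood, $t$ is bounded in $C^3$ and $|\nabla t|$ is bounded below.
\end{lemma}

\begin{proof}
Consider geodesic segments of length $r\le\e$, with the Liouville measure on their initial data. By Santal\'o's formula their crossings with $\partial F$ have distribution $r|\theta\cdot\nu|\,d\theta\,dS$, where $\theta$ is the direction and $\nu$ the normal. The total mass is $2\omega_{d-1}r\Per(F)$. If a segment crosses twice, then $|\theta\cdot\nu|\lesssim r$ at each crossing, by Rolle's theorem. Such crossings have mass $O(r^3)$. The segments with exactly one endpoint in $F$ therefore have measure $2\omega_{d-1}r\Per(F)+O(r^3)$. Multiplying by $\frac12r^{d-1}(1+O(r^2))$ and integrating over $0<r<\e$ gives the first claim.

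In normal coordinates at $x$ the level set is $z_d=-\frac12\sum_{j<d}\kappa_jz_j^2+O(|z|^3)$, and the volume density is $1+O(|z|^2)$. The two parts of the ball thus differ in volume by
\[
\int_{|z'|<\e}\sum_{j<d}\kappa_jz_j^2\,dz'+O(\e^{d+2})=\sigma\e^{d+1}H(x)+O(\e^{d+2}).\qedhere
\]
\end{proof}

\begin{lemma}\label{conc}
Let $\rho^{-1/2}\le\beta\le1$. Let $S$ be a disjoint union of sets $S_1,\dots,S_q$ of diameter $O(\e)$ and volume $O(\beta\e^d)$, such that each ball of radius $\e$ meets $O(1)$ of them. Let $|\psi|\le1$ be supported in $S$. Let $|\kappa(x,x')|\le1$ vanish unless $x\in S$ and $\dist(x,x')<\e$, and put $\bar\kappa(x)=n\int\kappa(x,x')\,dx'$. Then w.h.p.
\begin{align}
\Big|\sum_i\psi(X_i)-n\int\psi\Big|&\lesssim(\log n)\sqrt{q\beta\rho},\label{lin}\\
\Big|\sum_{i\ne k}\kappa(X_i,X_k)-n^2\iint\kappa\Big|&\lesssim(\log n)\sqrt q\,\big(\beta\rho^{3/2}+\sqrt{\beta\rho}\,\|\bar\kappa\|_\infty\big).\label{pair}
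\end{align}
\end{lemma}

\begin{proof}
We may replace the sample by a Poisson process of intensity $n$, because conditioning on its having $n$ points multiplies probabilities by $O(\sqrt n)$. Then \eqref{lin} is Bernstein's inequality.

Put $g_i=\sum_{k\ne i}\kappa(X_i,X_k)-\bar\kappa(X_i)$ and $Y_p=\sum_{X_i\in S_p}g_i$. In view of \eqref{lin} applied to $\bar\kappa$, it remains to bound $\sum_pY_p$. By Mecke's formula $\EE Y_p=0$. By the same formula and Bernstein's inequality, w.h.p. all $|g_i|\lesssim\sqrt{\rho\log n}$ and each $S_p$ contains $O(\beta\rho)$ points. Hence $|Y_p|\lesssim\beta\rho^{3/2}\sqrt{\log n}$ w.h.p. Since $\EE Y_p^2\lesssim n^4$, truncation at this level changes the mean by an arbitrarily large negative power of $n$. Finally, $Y_p$ depends only on the points within $\e$ of $S_p$, so these variables split into $O(1)$ families of independent variables. Hoeffding's inequality for each family gives \eqref{pair}.
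\end{proof}

For a smooth set $F$, apply \eqref{pair} with $\beta=1$ and $q\lesssim\e^{1-d}$. Since $n^2\e^{d+1}=\rho^2\e^{1-d}$, Lemma \ref{bias}, \eqref{young} and Hoeffding's inequality for $\mu_n(F)$ show that w.h.p.
\begin{equation}\label{fixed}
|E_n(F)-\Per(F)|+\big|\mu_n(F)-|F|\big|\lesssim\Err .
\end{equation}
Taking for $F$ a Cheeger set, we obtain the easy half of \eqref{main}:
\begin{equation}\label{upper}
h_n\le h+C\Err\le2h .
\end{equation}

\subsection{Localization of discrete minimizers}
The next lemma is qualitative. Its first part is a version of the consistency theorems cited above.

\begin{lemma}\label{local}
Fix Cheeger sets $F_1,\dots,F_q$ and numbers $\gamma_j>0$ such that every Cheeger set $F$ satisfies $|F\triangle F_j|<\gamma_j/2$ for some $j$. There is $\gamma_*>0$, depending only on $M$, such that w.h.p. every discrete minimizer $A$ has the following properties.
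\begin{enumerate}
\item[(i)] $\mu_n(A\triangle F_j)\le\gamma_j$ for some $j$.
\item[(ii)] If $F$ is smooth and $\mu_n(A\triangle F)\le\gamma\le\gamma_*$, then $A$ and $F$ agree at all sample points farther than $C(\gamma^{1/d}+\e\log n)$ from $\partial F$. Here $C$ depends only on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $M$ into cells $Q_\nu$ of diameter at most $\e/10$ and volume $\asymp\e^d$. W.h.p. each cell contains between half and twice its expected number of points. We claim that every subset $S$ of the sample for which $m=\mu_n(S)$ is small satisfies
\begin{equation}\label{iso}
E_n(S)\gtrsim m/(m^{1/d}+\e).
\end{equation}
Let $\pi_\nu$ be the fraction of the points of $Q_\nu$ lying in $S$. If half of $S$ lies in cells with $\pi_\nu\le\frac12$, the bonds inside these cells give $E_n(S)\gtrsim m/\e$. Otherwise let $U=\sum\pi_\nu\Psi_\nu$, where $\{\Psi_\nu\}$ is a partition of unity with $\Psi_\nu\ge c$ on $Q_\nu$, $|\nabla\Psi_\nu|\lesssim1/\e$, and support within $\e/10$ of $Q_\nu$. Two cells whose supports meet are joined by $\gtrsim\rho^2|\pi_\nu-\pi_{\nu'}|$ cut bonds, so $\int|\nabla U|\lesssim E_n(S)$. Sobolev's inequality gives
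\[
m^{1-1/d}\lesssim\|U\|_{d/(d-1)}\lesssim E_n(S)+m,
\]
which proves \eqref{iso}. By \eqref{upper} and \eqref{iso}, every minimizer has $b(\mu_n(A))\ge c$.

(i) Use finer cells, of diameter at most $\e(\log n)^{-1/d}$ and volume $\asymp\e^d/\log n$. W.h.p. their counts are $1+o(1)$ times the expected ones. Let $\pi(x)$ be the fraction of points of $A$ in the cell of $x$. For a radius $\tilde\e=(1-o(1))\e$,
\[
\iint_{\dist(x,x')<\tilde\e}\big[\pi(x)(1-\pi(x'))+\pi(x')(1-\pi(x))\big]\le(2+o(1))\,\sigma\tilde\e^{\,d+1}E_n(A).
\]
The integrand dominates both $|\pi(x)-\pi(x')|$ and $\pi(x)(1-\pi(x))$. We now use the following result of \cite{BBM,Pon}. If $u_j$ are uniformly bounded on a Euclidean ball $B$, $\e_j\to0$, and the numbers
\[
\e_j^{-d-1}\iint_{x,x'\in B,\ |x-x'|<\e_j}|u_j(x)-u_j(x')|
\]
are bounded, then $(u_j)$ is precompact in $L^1(B)$; if $u_j\to u$, their lower limit is at least $2\sigma|Du|(B)$. Apply this in small, almost isometric charts. Any sequence of minimizers with $n\to\infty$ has a subsequence along which $\pi\to\one_F$ in $L^1$, with $\Per(F)\le\liminf E_n(A)\le h\,b(|F|)$ and $b(|F|)\ge c$. Thus $F$ is a Cheeger set. Since the $F_j$ are smooth, (i) follows.

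(ii) By minimality, $E_n(A)\le E_n(B)+h_n\mu_n(A\triangle B)$ for every $B$. Take $B=A\setminus S_\tau$, where $S_\tau=\{x\in A:\dist(x,F)>\tau\}$, and put $m(\tau)=\mu_n(S_\tau)$. A point of $S_\tau$ bonded to $B$ does not belong to $S_{\tau+\e}$, and all degrees are $O(\rho)$. Hence
\[
E_n(S_\tau)\le 2h\,m(\tau)+C\,\frac{m(\tau)-m(\tau+\e)}{\e}.
\]
For small $\gamma_*$, \eqref{iso} absorbs the first term on the right. Consequently $m$ is halved when $\tau$ increases by $C(m^{1/d}+\e)$. Since $m(0)\le\gamma$, it vanishes after $O(\log n)$ halvings, at some $\tau\le C(\gamma^{1/d}+\e\log n)$. The same argument applies to the complements.
\end{proof}

\section{Control volumes and long range differences}

Fix a Cheeger set $F_0$ and let $\Sigma=\partial F_0$. Reparametrizing the normal geodesics, we obtain coordinates $(y,s)$ near $\Sigma$, with $y\in\Sigma$, in which $F_0=\{s<0\}$ and the volume element is $dy\,ds$. Let $\delta>0$ be small compared with the width of this neighbourhood and with the injectivity radius of $\Sigma$. It will be chosen in Section 5. In the present section the implied constants do \emph{not} depend on $\delta$.

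\smallskip\noindent
\emph{Reference sets.} For a unit vector $\theta\in T_y\Sigma$ write $y_r=\exp_y(r\theta)\in\Sigma$. Let $Tf(y)$ be the mean of $f(y_r)$ over $\theta$ and over $r\in[2\delta/3,\delta]$. The operator $T$ is a contraction of $L^2(\Sigma)$ with bounded kernel, hence compact. Let $e_1,\dots,e_N$ be the first $N$ orthonormal eigenfunctions of the Laplacian of $\Sigma$, let $\mathcal V$ be their span, and let $P$ be the projection onto $\mathcal V$. We take $N=N(\delta)$ so large that $\mathcal V$ contains the constants and
\begin{equation}\label{TN}
\|T(1-P)\|\le\tfrac12 .
\end{equation}

Let $H[\varphi](y)$ be the mean curvature of the graph $s=\varphi(y)$. The map $\varphi\mapsto H[\varphi]$ is smooth from $C^{4,1/2}$ to $C^{2,1/2}$ near zero. The function $H[0]$ is constant, and the derivative at zero is $-\Delta$ plus a smooth potential. After increasing $N$, the compression of this derivative to the range of $1-P$ is coercive, hence invertible by Schauder theory. The implicit function theorem gives, for small $m\in\mathcal V$, a function $\varphi_m$ with
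\begin{equation}\label{LS}
P\varphi_m=m,\qquad H[\varphi_m]\in\mathcal V .
\end{equation}
It is smooth by elliptic regularity. We restrict $m$ to a ball in which $\|\varphi_m\|_{C^4}<\delta/4$.

A \emph{reference set} $F$ is obtained by replacing the boundary of $F_0$ by the graph of $\varphi_m$, where all coordinates of $m$ lie in $n^{-1}\mathbb Z$. There are polynomially many reference sets. For each of them put $t=s-\varphi_m(y)$. The volume element is $dy\,dt$, and Lemma \ref{bias} gives
\begin{equation}\label{curv}
H_\e(y,t)=H[\varphi_m](y)+O(|t|+\e).
\end{equation}

\smallskip\noindent
\emph{A discrete Gauss--Green formula.} Let $F$ be a reference set. A subset $A$ of the sample is \emph{admissible} if it agrees with $F$ outside $\{|t|<\delta/2\}$ and $E_n(A)\le h$. Write $t_i=t(X_i)$, $u_i=\one_A(X_i)$ and $v_i=u_i-\one_F(X_i)$. A bond with $t_i<t_k$ is \emph{inverted} if $u_k=1$ and $u_i=0$. Put
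\[
I=\frac{\#\{\text{inverted bonds}\}}{\sigma n^2\e^{d+1}},\qquad
\Hd_i=\frac1{\sigma n\e^{d+1}}\sum_{k:\ \dist(X_i,X_k)<\e}\sgn(t_k-t_i).
\]
On every bond $|u_i-u_k|=(u_i-u_k)+2(u_k-u_i)_+$, and $F$ has no inverted bonds. Summation by parts therefore gives
\begin{equation}\label{GG}
E_n(A)=E_n(F)+\frac1n\sum_iv_i\Hd_i+2I .
\end{equation}
This identity does not use the bound on $E_n(A)$.

We call $\Hd_i-H_\e(X_i)$ the \emph{ghost force} at $X_i$. It is present even for a flat interface in a flat manifold. Its typical size is $\e^{-1}\rho^{-1/2}$, which need not be small. We shall control its work by means of $I$. Set
\[
\lambda=\lambda_0+\sqrt I .
\]
For admissible sets $I\le E_n(A)\le h$, so that $\lambda\lesssim1$.

\smallskip\noindent
\emph{Control volumes.} Let $\e'=c_0\e$, with $c_0\le1$ so small that $\dist_\Sigma(y,y')+|t-t'|\le10\e'$ implies $\dist(x,x')<\e$. Partition $\Sigma$ into cells of diameter at most $\e'$ and area $\asymp\e^{d-1}$. Partition the $t$-axis into \emph{slabs} $[j\ell,(j+1)\ell)$, where $\ell=\lambda_0\e'$. A \emph{box} is the product of a cell and a slab. Its expected number of points is $\asymp\lambda_0\rho\ge\sqrt\rho$. Hence w.h.p., for all reference sets, every box in $\{|t|<3\delta\}$ contains between half and twice this number. We work on that event.

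Let $\pi(y,t)$ be the fraction of points of $A$ in the box containing $(y,t)$, extended by $\one_{t<0}$ for $|t|\ge\delta$. Define
\[
\chi=\one_{\pi\ge1/2},\qquad w=\chi-\one_{t<0},\qquad f(y)=\int w(y,t)\,dt .
\]
Thus $w$ is constant on boxes and supported in $\{|t|\le\delta\}$, and $|f|\le\delta$. Let $\langle\cdot\rangle$ denote integration over $y$ and $t$ and averaging over $\theta$. We measure differences of $\chi$ by
\[
\Omega(r,s)=\big\langle|\chi(y_r,t+s)-\chi(y,t)|\big\rangle,\qquad
\Omega^+(r,s)=\big\langle(\chi(y_r,t+s)-\chi(y,t))_+\big\rangle .
\]
The geodesic flow of $\Sigma$ preserves the measure. Both functions are therefore subadditive in $(r,s)$ and even in $r$. Moreover $\Omega(-r,-s)=\Omega(r,s)$, and
\begin{equation}\label{signed}
\Omega(r,s)=2\Omega^+(r,s)+s|\Sigma| .
\end{equation}

\begin{lemma}\label{boxes}
For every admissible set:
\begin{enumerate}
\item[(i)] $\Omega(r,s)\lesssim\lambda(\e+|r|)+|s|$ for all $r,s$;
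\item[(ii)] $\frac1n\sum_i|v_i-w(X_i)|\lesssim\e\lambda$;
\item[(iii)] $\big(\int|w|\big)^2\lesssim\int|t||w|\lesssim\delta^2\lambda^2+\|Pf\|_2^2+\e^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Xi(r,s)=\langle\pi(y_r,t+s)(1-\pi(y,t))\rangle$, so that $\Omega^+\le4\Xi$. Suppose that $0\le r\le\e'$ and $\ell\le s\le\e'$. The box of $(y_r,t+s)$ then lies in a higher slab than that of $(y,t)$, and all sample points of one are bonded to all those of the other. Counting the inverted bonds between pairs of boxes gives
\begin{equation}\label{inv}
\int_{\e'/2}^{\e'}\int_\ell^{\e'}\Xi(r,s)\,ds\,dr\lesssim\e^3I .
\end{equation}

(i) Let $\lambda'=\min(2\lambda,1)\asymp\lambda$ and $Z=[\e'/2,\e']\times[\lambda'\e'/2,\lambda'\e']$. By \eqref{inv} the mean of $\Xi$ over $Z$ is $O(\e I/\lambda)=O(\e\lambda)$. By \eqref{signed} the same holds for $\Omega$. Average the inequality
\[
\Omega(r,s)\le\Omega(r+r',s+s')+\Omega(r',s')
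\]
over $(r',s')$ in the concentric rectangle of half the size of $Z$. We obtain $\Omega(r,s)\lesssim\e\lambda$ for $|r|\le\e'/8$ and $|s|\le\lambda'\e'/8$. Subadditivity gives (i).

(ii) Let $z=(y,t)$ and $z^\pm=(y_{\pm r},t\pm s)$. Considering the cases $\chi(z^-)=0$, $\chi(z^+)=1$, and the remaining one, we find
\[
\min(\pi,1-\pi)(z)\le2\pi(z)(1-\pi(z^-))+2\pi(z^+)(1-\pi(z))+|\chi(z^+)-\chi(z^-)| .
\]
Thus $\int\min(\pi,1-\pi)\le4\Xi(r,s)+\Omega(2r,2s)$, and averaging over $Z$ bounds this by $C\e\lambda$. The left side of (ii) is at most $2\int\min(\pi,1-\pi)$.

(iii) The first inequality holds because $|w|\le1$. For the second, fix $y$ and note that $\int_{-\delta}^\delta\chi\,dt=\delta+f$. Hence
\[
\iint_{t>t'}\chi(t)(1-\chi(t'))\,dt\,dt'=\int_{-\delta}^\delta(t+\delta)\chi\,dt-\frac{(\delta+f)^2}2=\int tw\,dt-\frac{f^2}2 .
\]
Since $tw=|t||w|$, integration over $y$ gives
\begin{equation}\label{moment}
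\int|t||w|=\frac12\|f\|_2^2+\int_0^{2\delta}\Omega^+(0,s)\,ds .
\end{equation}
For $s\in[\e'/2,\e']$, average $\Omega^+(0,s)\le\Omega^+(r,s')+\Omega^+(r,s-s')$ over $r\in[\e'/2,\e']$ and $s'\in[\e'/8,\e'/4]$. By \eqref{inv}, $\Omega^+(0,s)\lesssim sI$. This extends to all $s\ge\e'/2$ by subadditivity. For smaller $s$ we use (i). The last integral in \eqref{moment} is therefore $O(\delta^2I+\e^2)$.

It remains to estimate $f$. Let $\Phi(x)=\sqrt{1+x^2}-1$. Let $\Gamma(r)$ be the integral over $y$, averaged over $\theta$, of $\Phi\big((f(y_r)-f(y))/r\big)$. With $x=f(y_r)-f(y)$ and $r\in[\e'/2,\e']$,
\[
\int(\chi(y_r,t+s)-\chi(y,t))_+\,dt\ge(x-s)_+,\qquad
\int_\ell^{\e'}(x-s)_+\,ds\ge c\e^2\Phi(x_+/r)-C\ell^2 .
\]
Reversing the geodesic exchanges $x$ and $-x$. So \eqref{inv} shows that the mean of $\Gamma$ over $[\e'/2,\e']$ is $O(I+\lambda_0^2)=O(\lambda^2)$. By Jensen's inequality and the invariance of the measure, $\Gamma(kr)\le\Gamma(r)$ for all positive integers $k$. Taking $k=\lceil\delta/\e'\rceil$, we see that the mean of $\Gamma$ over $[2\delta/3,\delta]$ is $O(\lambda^2)$. At these radii the argument of $\Phi$ is at most $3$ in modulus, so $\|f-Tf\|_2\lesssim\delta\lambda$. Together with \eqref{TN} this gives $\|f\|_2\lesssim\delta\lambda+\|Pf\|_2$. Now (iii) follows from \eqref{moment}.
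\end{proof}

\section{The work of the ghost forces}

Constants in this section may depend on $\delta$. We regard the functions $e_k$ as independent of $t$.

\begin{proposition}\label{ghost}
W.h.p., for all reference sets $F$ and all admissible sets $A$,
\[
\Big|\frac1n\sum_iv_i\Hd_i-\int wH_\e\Big|+\max_{k\le N}\Big|\frac1n\sum_iv_ie_k(X_i)-\int we_k\Big|\lesssim\lambda_0\lambda .
\]
\end{proposition}

For a bounded function $\Theta$ supported in $\{|t|<2\delta\}$, put
\[
\G(\Theta)=\frac1n\sum_i\Theta(X_i)\Hd_i-\int\Theta H_\e .
\]
We cannot apply Lemma \ref{conc} to $\Theta=w$, because $w$ depends on the sample. Instead we pass from $w$, through successively wider control volumes, to a globally continuous function $U$. Each increment is expanded in deterministic test functions. For $U$ itself we use the counterpart of the identity in \cite{MMR}:
\begin{equation}\label{bondrep}
\frac1n\sum_iU(X_i)\Hd_i=-\frac1{\sigma n^2\e^{d+1}}\sum_{\text{bonds},\ t_i<t_k}\ \int_{[X_i,X_k]}dU ,
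\end{equation}
where $[X_i,X_k]$ is the geodesic segment. The right side involves only the gradient of $U$, so ghost forces do not accumulate over regions where $U$ is constant.

\begin{proof}[Proof of Proposition \ref{ghost}]
By Bernstein's inequality, w.h.p. all the relevant points satisfy
\[
|\Hd_i|\lesssim1+\e^{-1}\rho^{-1/2}\log n\lesssim\lambda_0/\e .
\]
By Lemma \ref{boxes}(ii) we may therefore replace $v_i$ by $w(X_i)$ in both sums. We first estimate $\G(w)$.

\smallskip\noindent
\emph{Scales.} Let $r_p=2^p\e$ for $0\le p\le J$. Choose $J$ so that $r_J$ is small compared with the injectivity radius of $\Sigma$ and
\[
2^J\asymp\min(\rho^{1/3},\e^{-1})\quad(d=2),\qquad 2^J\asymp\e^{-1}\quad(d\ge3).
\]
Put $a_p=(\log n)\rho^{-1/2}2^{-p(d-1)/2}$. The sum $\sum_{p\le J}2^pa_p$ is $O(\rho^{-1/3}\log n)$ if $d=2$ and $O(\rho^{-1/2}\log^2n)$ if $d\ge3$. Using also \eqref{young}, we have
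\begin{equation}\label{scales}
\sum_{p\le J}2^pa_p\lesssim\lambda_0,\qquad a_J\lesssim\Err .
\end{equation}

Let $\Theta$ be deterministic, bounded by one, and supported in $O(2^{p(d-1)})$ boxes of a single slab. Apply \eqref{pair} with $\beta=\lambda_0$ and $\kappa=\Theta(x)\sgn(t'-t)\one_{\dist(x,x')<\e}$. Here $\bar\kappa=\sigma\rho\e H_\e\Theta=O(\rho\e)$, and $\e\le\lambda_0$. So w.h.p.
\begin{equation}\label{thin}
|\G(\Theta)|\lesssim a_p\,r_p^{d-1}\,\ell/\e .
\end{equation}
Only polynomially many test functions will occur, and none of them depends on $A$.

\smallskip\noindent
\emph{Widening the control volumes.} Let $B^0_\nu$ be the cells of $\Sigma$ and $\Psi^0_\nu$ their indicators. For $p\ge1$ let $\{\Psi_\nu^p\}$ be a smooth partition of unity on $\Sigma$, subordinate to balls $B^p_\nu$ of radius $r_p$ with bounded overlap, with $|\nabla\Psi^p_\nu|\lesssim1/r_p$. Let $w^p_\nu(t)$ be the mean of $w(\cdot,t)$ over $B_\nu^p$. It is constant on each slab. Define $W_p=\sum_\nu w^p_\nu(t)\Psi^p_\nu(y)$. Then $W_0=w$, and
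\[
W_p-W_{p+1}=\sum_{\nu,\nu'}(w_\nu^p-w_{\nu'}^{p+1})\,\Psi_\nu^p\Psi^{p+1}_{\nu'} .
\]
Sums over $\nu,\nu'$ are restricted to overlapping supports. Comparing the two means in geodesic polar coordinates and using Lemma \ref{boxes}(i), we get
\begin{equation}\label{horiz}
r_p^{d-1}\sum_{\nu,\nu'}\int|w_\nu^p-w^{p'}_{\nu'}|\,dt\lesssim\sup_{|r|\le Cr_p}\Omega(r,0)\lesssim\lambda r_p,\qquad p'\in\{p,p+1\}.
\end{equation}
Apply \eqref{thin} to the restriction of each $\Psi_\nu^p\Psi_{\nu'}^{p+1}$ to each slab. It follows that
\begin{equation}\label{incr}
|\G(W_p-W_{p+1})|\lesssim2^pa_p\lambda .
\end{equation}

\smallskip\noindent
\emph{The continuous function.} Write $\Psi_\nu=\Psi^J_\nu$. Let $\phi_j(t)$ be the piecewise linear hat functions with nodes $j\e$. Let $U_{\nu j}$ be the mean of $w^J_\nu$ over the support of $\phi_j$, and set
\[
U=\sum_{\nu,j}U_{\nu j}\Psi_\nu(y)\phi_j(t).
\]
By Lemma \ref{boxes}(i), $\int|w(y,t+s)-w(y,t)|\lesssim\e$ for $|s|\le4\e$. This and \eqref{horiz} imply
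\begin{gather}
r_J^{d-1}\sum_{\nu,j}\int_{|t-j\e|\le2\e}|w_\nu^J-U_{\nu j}|\,dt\lesssim\e,\label{vert}\\
r_J^{d-1}\sum_{\nu,j}|U_{\nu,j+1}-U_{\nu j}|\lesssim1,\qquad
r_J^{d-1}\sum_{\nu,\nu',j}|U_{\nu j}-U_{\nu'j}|\lesssim2^J\lambda .\label{mesh}
\end{gather}
Since $W_J-U=\sum(w^J_\nu-U_{\nu j})\Psi_\nu\phi_j$, estimates \eqref{thin} and \eqref{vert} give $|\G(W_J-U)|\lesssim a_J$.

Next expand the gradient of $U$ in its mesh differences:
\[
dU=\sum_{\nu,j}(U_{\nu,j+1}-U_{\nu j})\,\zeta_{\nu j}+2^{-J}\sum_{\nu,\nu',j}(U_{\nu j}-U_{\nu'j})\,\zeta_{\nu\nu'j},
\]
where
\[
\zeta_{\nu j}=\e^{-1}\Psi_\nu\one_{j\e<t<(j+1)\e}\,dt,\qquad \zeta_{\nu\nu'j}=2^J\phi_j\Psi_{\nu'}\,d\Psi_\nu .
\]
Each of these deterministic forms $\zeta$ has size $O(1/\e)$. Its support is covered by $O(2^{J(d-1)})$ balls of radius $\e$. Thus \eqref{pair} applies, with $\beta=1$, to the bounded kernel
\[
\kappa_\zeta(x,x')=\one_{\dist(x,x')<\e}\,\one_{t<t'}\int_{[x,x']}\zeta .
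\]
It shows that w.h.p.
\[
\frac1{n^2\e^{d+1}}\Big|\sum_{i\ne k}\kappa_\zeta(X_i,X_k)-n^2\iint\kappa_\zeta\Big|\lesssim a_Jr_J^{d-1}.
\]
The identity \eqref{bondrep} also holds for $\int UH_\e$, with the sum over bonds replaced by $n^2$ times the corresponding double integral. Subtracting the two identities and using \eqref{mesh}, we get $|\G(U)|\lesssim a_J$. With \eqref{incr} and \eqref{scales},
\[
|\G(w)|\lesssim\lambda\sum_{p<J}2^pa_p+a_J\lesssim\lambda_0\lambda .
\]

\smallskip\noindent
\emph{The moments.} Let $\G_k(\Theta)=\frac1n\sum_i(\Theta e_k)(X_i)-\int\Theta e_k$. By \eqref{lin} and $\e\le\lambda_0$, this functional also satisfies \eqref{thin}. Hence $|\G_k(w-U)|\lesssim\lambda_0\lambda$ as before. Finally \eqref{lin}, with $\beta=1$, gives $|\G_k(\Psi_\nu\phi_j)|\lesssim a_Jr_J^{d-1}\e$. There are $O(r_J^{1-d}\e^{-1})$ terms in $U$, and $|U_{\nu j}|\le1$. So $|\G_k(U)|\lesssim a_J$.
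\end{proof}

\section{The rate of convergence}

\begin{proposition}\label{rate}
Let $2\le d\le7$, or let $d\ge8$ and assume \eqref{smooth}. For every $K$ there are $C$ and $n_0$, depending only on $M$ and $K$, with the following property. If $n\ge n_0$ and \eqref{range} holds, then with probability at least $1-n^{-K}$
\[
|h_n-h|\le C\Err=C\big(\e^2+(\log n)^4(n\e^d)^{-\alpha}\big).
\]
On the same event, for every discrete minimizer $A$ there is a smooth set $F$ with
\[
\frac{\Per(F)}{b(|F|)}\le h+C\Err,\qquad \mu_n(A\triangle F)\le C\Err^{1/2}.
\]
\end{proposition}

We compare $A$ with the reference set having the same low modes. The remaining modes are controlled by the inverted bonds. This is why no stability assumption on $F_0$ is needed.

\begin{proof}
Fix a Cheeger set $F_0$. We write $C$ for constants independent of $\delta$ and $C_\delta$ for the others. Let $A$ be a minimizer with $\mu_n(A\triangle F_0)\le\gamma$. If $\gamma$ is small in terms of $\delta$, then $A$ agrees with $F_0$ outside $\{|s|<\delta/4\}$, by Lemma \ref{local}(ii). Choose $m=\sum m_ke_k$, with $m_k\in n^{-1}\mathbb Z$, such that
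\[
\Big|m_k-\frac1n\sum_i\big(u_i-\one_{F_0}(X_i)\big)e_k(X_i)\Big|\le\frac1n .
\]
Then $|m|\le C_\delta(\gamma+1/n)$. After decreasing $\gamma$, this $m$ defines a reference set $F$. The set $A$ is admissible for it, since $E_n(A)\le h_n/2\le h$.

By \eqref{LS}, $\int(\one_F-\one_{F_0})e_k=m_k$. Hoeffding's inequality, applied to all reference sets, and \eqref{young} show that w.h.p.
\[
\Big|\frac1n\sum_iv_ie_k(X_i)\Big|\le C_\delta\Err,\qquad k\le N .
\]
Recall that $\mathcal V$ contains the constants and that $\Err\le\lambda_0\lambda$. From \eqref{fixed} and Proposition \ref{ghost} we deduce
\begin{equation}\label{modes}
\big|\mu_n(A)-|F|\big|\le C_\delta\Err,\qquad \|Pf\|_2\le C_\delta\lambda_0\lambda .
\end{equation}
Since $H[\varphi_m]\in\mathcal V$, we have $\int wH[\varphi_m]=\int_\Sigma(Pf)H[\varphi_m]$. Therefore, by \eqref{curv} and Lemma \ref{boxes}(iii),
\[
\Big|\int wH_\e\Big|\le C\|Pf\|_2+C\int(|t|+\e)|w|\le C_\delta\lambda_0\lambda+C_1\delta^2\lambda^2,
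\]
where $C_1$ does not depend on $\delta$. Inserting this, \eqref{fixed} and Proposition \ref{ghost} into \eqref{GG}, we obtain
\[
E_n(A)\ge\Per(F)+2I-C_\delta\lambda_0\lambda-C_1\delta^2\lambda^2 .
\]
Now fix $\delta$ with $C_1\delta^2\le\frac14$. This also fixes $\gamma=\gamma(F_0)$. Since $\lambda=\Err^{1/2}+I^{1/2}$, Young's inequality gives $E_n(A)\ge\Per(F)+I-C\Err$. With \eqref{modes},
\begin{equation}\label{final}
h\,b(|F|)+I\le\Per(F)+I\le h_n\,b(|F|)+C\Err .
\end{equation}
As $b(|F|)\ge c$, this proves $h_n\ge h-C\Err$. By \eqref{upper} it also proves $I\le C\Err$ and the bound for $\Per(F)/b(|F|)$. Lemma \ref{boxes}(ii) and (iii) then give
\[
\mu_n(A\triangle F)\le C\e\lambda+2\int|w|\le C\Err^{1/2}.
\]

Finally, the compact family of Cheeger sets is covered by finitely many $L^1$-balls with centers $F_0$ and radii $\gamma(F_0)/2$. By Lemma \ref{local}(i), w.h.p. the argument applies to every discrete minimizer with one of these centers.
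\end{proof}

\begin{remark}
Suppose that $\Per(F)/b(|F|)-h$ dominates a multiple of the squared $L^1$-distance from $F$ to the Cheeger sets. Then the set $F$ in Proposition \ref{rate} lies within $C\Err^{1/2}$ of a Cheeger set. We do not claim that this rate for the cuts is optimal.
\end{remark}

\begin{remark}
If $M$ is embedded in a Euclidean space, one may define bonds by the ambient distance. That graph lies between the geodesic graphs of radii $\e$ and $\e+C\e^3$. Cuts are monotone in the edge set, so the bound for $|h_n-h|$ holds for it as well.
\end{remark}

\section{Optimality of the rate}

In this section we construct cuts which gain from the ghost forces as much as Proposition \ref{rate} allows, up to the logarithm. For $d\ge3$ it suffices to move individual points across the interface. For $d=2$ it is better to displace whole arcs.

\begin{proposition}
Assume \eqref{smooth} and \eqref{range}. There are $c,C>0$, depending only on $M$, such that for large $n$
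\begin{equation}\label{lower}
\EE(h-h_n)\ge c\rho^{-\alpha}-C\e^2 .
\end{equation}
If $M$ is a round sphere, of any dimension $d\ge2$, then
\[
\EE(h-h_n)\ge c(\e^2+\rho^{-\alpha}).
\]
\end{proposition}

\begin{proof}
Let $F=F_0$ be a Cheeger set, and take $t=s$. For every subset $A$ of the sample,
\[
b(|F|)h_n\le E_n(A)+h_n\big|\mu_n(A)-|F|\big| .
\]
We always have $h_n\lesssim\e^{-d-1}\le n^2$, and \eqref{upper} holds w.h.p. Hence, for any choice of $A$ depending on the sample,
\begin{equation}\label{test}
b(|F|)\,\EE h_n\le\Per_\e(F)+\EE\big[E_n(A)-E_n(F)\big]+C\,\EE|\mu_n(A)-\mu_n(F)|+Cn^{-1/2}.
\end{equation}
The last term is negligible by \eqref{young}, and $\Per_\e(F)\le h\,b(|F|)+C\e^2$.

\smallskip\noindent
\emph{The case $d\ge3$.} Let $g_i=\Hd_i-\EE[\Hd_i\mid X_i]$. Given $X_i$, the sum defining $\Hd_i$ has independent terms with values $0,\pm1$, each nonzero with probability $\asymp\e^d$. Its second and fourth centered moments give
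\[
\EE\big[|g_i|\mid X_i\big]\ge c\,\e^{-1}\rho^{-1/2}.
\]
Let $\ell_1=\tau\e\rho^{-1/2}$, with $\tau>0$ small. Let $A$ agree with $F$ outside $\{|t|<\ell_1\}$. Inside this layer, put $X_i$ in $A$ exactly when $g_i<0$. For points of the layer,
\[
\EE[v_ig_i\mid X_i]=-\tfrac12\EE\big[|g_i|\mid X_i\big],\qquad \EE[\Hd_i\mid X_i]=O(1).
\]
Both endpoints of an inverted bond lie in the layer, so $\EE I\le C\ell_1^2/\e^2$. By \eqref{GG},
\[
\EE\big[E_n(A)-E_n(F)\big]\le(-c\tau+C\tau^2)\rho^{-1}+C\ell_1 .
\]
Also $\EE|\mu_n(A)-\mu_n(F)|\le C\ell_1$, and $\ell_1\le\e^2+\tau^2\rho^{-1}$. For small $\tau$, \eqref{test} gives \eqref{lower}.

\smallskip\noindent
\emph{The case $d=2$.} Let $L=L_0\rho^{1/3}$, where $L_0$ is a large constant. If $L\e$ exceeds a small constant, then $\rho^{-2/3}\lesssim\e^2$, and we take $A=F$ in \eqref{test}. Otherwise choose $\asymp(L\e)^{-1}$ arcs of $\Sigma$, of length $L\e$ and at mutual distance at least $L\e$. On the $j$th arc choose a compactly supported function $\psi_j$ with
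\[
\int\psi_j=0,\qquad|\psi_j|\le10\e,\qquad|\psi_j'|\le C/L,
\]
which equals $10\e$ on a subarc of length $L\e/4$. Let $F_j$ be bounded by the graph $t=\psi_j(y)$, and put $\Delta_j=E_n(F_j)-E_n(F)$.

We have $|F_j|=|F|$, and $H_\e$ differs from a constant by $O(\e)$ on $F_j\triangle F$. Both endpoints of a bond inverted for $F_j$ lie within $O(\e/L)$ of the graph, near the $j$th arc. Taking expectations in \eqref{GG}, we find
\begin{equation}\label{cost}
|\EE\Delta_j|\lesssim L\e\,(\e^2+L^{-2}).
\end{equation}
Next write $\sigma n^2\e^3\Delta_j=\sum_{i<k}\kappa(X_i,X_k)$, with a symmetric kernel taking the values $0,\pm1$. The function $\kappa_1(x)=\int\kappa(x,x')\,dx'$ is $O(\e^2)$ and is supported in a set of area $O(L\e^2)$. It is at most $-c\e^2$ on a set of area $\gtrsim L\e^2$, namely within $\e/2$ of the middle half of the subarc.

The linear part of Hoeffding's decomposition of this sum therefore has variance $\asymp L\rho^3$ and fourth moment $O(L^2\rho^6)$. Its mean absolute value is $\gtrsim L^{1/2}\rho^{3/2}$. The degenerate part has variance $O(n^2\iint\kappa^2)=O(L\rho^2)$. Consequently
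\begin{equation}\label{gain}
\EE|\Delta_j-\EE\Delta_j|\gtrsim\e\sqrt{L/\rho}.
\end{equation}

Form $A$ by displacing exactly those arcs for which $\Delta_j<0$. No bond joins two modified regions, so the changes add. Since
\[
\EE\min(0,\Delta_j)\le|\EE\Delta_j|-\tfrac12\EE|\Delta_j-\EE\Delta_j|,
\]
estimates \eqref{cost} and \eqref{gain} yield
\[
\EE\big[E_n(A)-E_n(F)\big]\le C\e^2+\big(CL_0^{-2}-cL_0^{-1/2}\big)\rho^{-2/3}.
\]
Moreover, because $|F_j|=|F|$,
\[
\EE|\mu_n(A)-\mu_n(F)|\le\sum_j\EE|\mu_n(F_j)-\mu_n(F)|\lesssim\frac1{L\e}\Big(\frac{L\e^2}n\Big)^{1/2}\le n^{-1/2}.
\]
For large $L_0$, \eqref{test} gives \eqref{lower}.

\smallskip\noindent
\emph{The sphere.} Let $r_0$ be its radius. By the spherical isoperimetric inequality the Cheeger sets are the hemispheres. Two uniform points at distance $r$ are separated by a fixed equator with probability $r/(\pi r_0)$. Hence
\[
\frac{\Per_\e(F)}{\Per(F)}=\frac{\int_0^\e r\,(r_0\sin(r/r_0))^{d-1}\,dr}{\int_0^\e r^d\,dr}\le1-c\e^2 .
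\]
Taking $A=F$ in \eqref{test}, we get $\EE(h-h_n)\ge c\e^2-Cn^{-1/2}$. Adding a large multiple of this inequality to \eqref{lower} and using \eqref{young} proves the last assertion.
\end{proof}

\end{document}
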